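\documentclass{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\BL{\operatorname{BL}}
\newcommand\BLt{\operatorname{BL}_{\Q/\Z}}
\newcommand\BLa{\operatorname{BL}_{\mathrm{ar}}}
\newcommand\rad{\operatorname{rad}}
\newcommand\codim{\operatorname{codim}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cC{\mathcal{C}}
\newcommand\f{\mathbf{f}}
\newcommand\g{\mathbf{g}}
\newcommand\h{\mathbf{h}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{On the discrete Brascamp--Lieb inequality for diffuse inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

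\begin{document}

\begin{abstract}
For every simple datum, we find the best constant in the discrete Brascamp--Lieb inequality on torsion-free groups when the inputs have no large atoms. It is the euclidean constant multiplied by a torsion factor. The proof is a lossless recursion in which a near-extremiser is used to localise itself, and it rests on an inverse theorem that we obtain from the lattice generated by the kernels of the datum. We deduce Shao's conjecture on additive energies in discrete cubes, together with its analogue for all Gowers norms. A related argument proves Tao's conjecture on the monotonicity of discrete entropy.
\end{abstract}

\maketitle

\section{Introduction}

Given linear surjections $L_j:\R^n\to\R^{n_j}$ and exponents $p_j>0$, $1\leq j\leq m$, let $\BL$ be the least constant for which
\begin{equation}\label{BL}
\int_{\R^n}\prod_{j=1}^m f_j(L_jx)^{p_j}\,dx\leq\BL\prod_{j=1}^m\Bigl(\int_{\R^{n_j}}f_j\Bigr)^{p_j}
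\end{equation}
for all nonnegative $f_j$. This is the Brascamp--Lieb inequality \cite{BL}. Lieb \cite{L} showed that the constant is approached by gaussians. Bennett, Carbery, Christ and Tao \cite{BCCT} showed that it is finite exactly when $\sum_jp_jn_j=n$ and
\begin{equation}\label{rank}
\dim V\leq\sum_{j=1}^mp_j\dim L_jV
\end{equation}
for all subspaces $V$. Such a datum is called \emph{simple} if \eqref{rank} is strict whenever $V$ is nonzero and proper.

When the $L_j$ are integer matrices they also map $G^n$ to $G^{n_j}$ for any abelian group $G$, and we may form
\[
\Lambda(\f)=\sum_{x\in G^n}\prod_{j=1}^mf_j(L_jx)^{p_j},\qquad f_j:G^{n_j}\to[0,\infty).
\]
Christ, Demmel, Knight, Scanlon and Yelick \cite{CDKSY} proved that if $p_j\leq1$ and \eqref{rank} holds for all subspaces of $\Q^n$, then
\begin{equation}\label{disc}
\Lambda(\f)\leq\prod_{j=1}^m\|f_j\|_1^{p_j}
\end{equation}
on $G=\Z$. The same follows on every torsion-free group, since any finite subset generates a subgroup with a homomorphism to $\Z$ that is injective on that subset. Point masses give equality in \eqref{disc}, so the number $\BL$ leaves no trace there. Conjectures in additive combinatorics \cite{S} and information theory \cite{T} predict that sharp euclidean constants return once point masses are excluded. Our main purpose is to prove this for the general Brascamp--Lieb inequality.

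\emph{Throughout, $n\geq2$, $n_j\geq1$, the $L_j$ are integer matrices and the datum is simple.} Let $\BLt$ be the least constant that may be inserted on the right of \eqref{disc} when $G=\Q/\Z$, and put
\[
\BLa=\BL\cdot\BLt.
\]

\begin{theorem}\label{main}
For each $\eps>0$ there is $\delta>0$ with the following property. If $G$ is a torsion-free abelian group and $\|f_j\|_\infty\leq\delta\|f_j\|_1<\infty$ for at least one $j$, then
\[
\Lambda(\f)\leq(1+\eps)\BLa\prod_{j=1}^m\|f_j\|_1^{p_j}.
\]
The number $\BLa$ is at most $1$, and it cannot be replaced by a smaller one, even for $G=\Z$.
\end{theorem}

No smoothness is assumed, and the supports may be arbitrary. The torsion factor is needed. For example, replacing the forms $x,y,x+y$ by $x,y,x+2y$ multiplies $\BL$ by $2^{p_2-1}$, but does not change the discrete problem on $\Q$. Applications are given in Section~\ref{apps}.

Earlier results of this kind concern particular data and, with one exception, give an unspecified gain over the constant $1$. Charalambides and Christ \cite{CC} obtained such a gain for Young's convolution inequality. Shao \cite{S} obtained one for additive energy, and Beker, Crmari\'c and Kova\v c \cite{BCK} for the Gowers norms. The exception, and the closest precedent known to us, is Tao's sharp inequality $H(X_1+X_2)\geq H(X_1)+\frac12\log2-o(1)$ for independent copies of a variable of large entropy \cite{T}. Recent work on locally compact groups \cite{CLL,WY} and on discrete nonlinear inequalities \cite{J} addresses different questions. We do not treat non-simple data, and our argument gives no explicit dependence of $\delta$ on $\eps$.

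Our approach is taken from the proof of the nonlinear Brascamp--Lieb inequality by Bennett, Bez, Buschenhenke, Cowling and Flock \cite{BBBCF}. They feed near-extremisers into an inequality of Ball \cite{Ball} so as to change scale at no cost, until the inputs are regular enough for \eqref{BL} to apply. To do the same here we must first know that near-extremisers have additive structure, and this is our second result.

A \emph{progression} of rank $r$ is a set $\{\sum_{i=1}^ra_iu_i:a_i\in\Z,\ |a_i|\leq M_i\}$. We write $A\preceq B$ if $A$ is covered by $O(1)$ translates of $B$. Let $\cL$ be the smallest family of subspaces of $\Q^n$ that contains $0$, $\Q^n$ and each $\ker L_j$, and is closed under sums and intersections. Let $\cR$ be the $\Q$-algebra generated by the projections onto $U$ along $U'$, where $U,U'\in\cL$ and $U\oplus U'=\Q^n$.

\begin{theorem}[Inverse theorem]\label{inverse}
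Let $G$ be a vector space over $\Q$. Suppose that the $f_j$ are finitely supported, $\|f_j\|_1\leq1$ and $\Lambda(\f)\geq\eta>0$. Then there are a number $N>0$, a progression $Q\subset G^n$ of rank $O(1)$, and sets $T_j$, each contained in a translate of $L_jQ$, such that
\begin{itemize}
\item[(i)] $|Q|\sim N^n$, $\ |L_jQ|\sim|T_j|\sim N^{n_j}$, and $f_j\sim N^{-n_j}$ on $T_j$;
\item[(ii)] $RQ\preceq Q$ for every $R\in\cR$.
\end{itemize}
The implicit constants depend only on the datum and $\eta$, and in \textup{(ii)} also on $R$.
\end{theorem}

For Young's inequality this is essentially the combination of the Balog--Szemer\'edi and Freiman theorems, whose use in the study of near-extremisers is familiar from \cite{Ch}. A general datum contains no visible convolution. We find one by means of the following algebraic fact.

\begin{theorem}\label{lattice}
Every member of $\cL$ has a complement in $\cL$, and $\Q^n$ is an irreducible $\cR$-module.
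\end{theorem}

\subsubsection*{Conventions}
A torsion-free group $G$ embeds in $G\otimes\Q$. We therefore assume, unless stated otherwise, that $G$ is a vector space over $\Q$, and by monotone convergence that inputs are finitely supported. Rational matrices are then allowed in \eqref{disc}. For $U\subset\Q^n$ we write $U_G=U\otimes G\subset G^n$.

Testing simplicity on a line shows that $P:=\sum_jp_j>1$. Testing it on $\ker L_j$, or using the scaling condition if this kernel is zero, shows that $p_j<1$. By the arithmetic--geometric mean inequality, if $a_j\in[0,1]$ and $t=P^{-1}\sum_jp_ja_j$, then
\begin{equation}\label{amgm}
\prod_ja_j^{p_j}\leq t\qquad\text{and}\qquad\prod_j(1-a_j)^{p_j}\leq1-t.
\end{equation}

\subsubsection*{Structure of the paper}
Section~\ref{apps} contains the applications, and Section~\ref{strategy} outlines the recursion. Theorems \ref{lattice}, \ref{inverse} and \ref{main} are proved in Sections \ref{seclat}, \ref{secinv} and \ref{secmain} respectively. Those three sections do not depend on Section~\ref{apps}.

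\section{Applications}\label{apps}

\subsection{Harmonic analysis}
The forms $x,y,x+y$, with exponents in $(0,1)$ summing to $2$, make up a simple datum. Here $\BLt=1$ by Young's inequality on discrete groups, and $\BL$ was computed in \cite{Be,BL}. Write $A_s=(s^{1/s}/s'^{1/s'})^{1/2}$. Theorem~\ref{main} and duality give the following.

\begin{corollary}
Let $1<p,q,r<\infty$ and $1/p+1/q=1+1/r$. For each $\eps>0$ there is $\delta>0$ such that
\[
\|f*g\|_r\leq(A_pA_qA_{r'}+\eps)\|f\|_p\|g\|_q
\]
on every torsion-free abelian group, provided that $\|f\|_\infty\leq\delta\|f\|_p$.
\end{corollary}

We also obtain a linear stability estimate for \eqref{disc}.

\begin{corollary}\label{stab}
Suppose that $\BLa<1$. There is $c>0$ such that, if $\|f_j\|_1=1$ for all $j$, then $\Lambda(\f)\leq1-c(1-\|f_i\|_\infty)$ for each $i$.
\end{corollary}

\begin{proof}
Let $\theta=1-\|f_i\|_\infty$, which we may assume is positive. Ball's identity \eqref{ball} below and \eqref{disc} give $\Lambda(\f)^k\leq\Lambda(\f^{*k})$, where $\f^{*k}$ consists of the $k$-fold convolution powers. A finitely generated torsion-free group embeds in $\R$, so the Kolmogorov--Rogozin inequality \cite{R} gives $\|f_i^{*k}\|_\infty\lesssim(k\theta)^{-1/2}$. If $k=\lceil C/\theta\rceil$ with $C$ large, then Theorem~\ref{main} yields $\Lambda(\f)^k\leq(1+\BLa)/2$. Now take $k$th roots.
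\end{proof}

\subsection{Additive combinatorics}
For $k\geq2$ and a finite set $A\subset\Z^d$, let
\[
\mathcal P_k(A)=\#\{(x,h_1,\dots,h_k):x+\omega_1h_1+\dots+\omega_kh_k\in A\text{ for all }\omega\in\{0,1\}^k\}.
\]
Thus $\mathcal P_2(A)$ is the additive energy of $A$. Let $t_{k,N}$ be the least $t$ such that $\mathcal P_k(A)\leq|A|^t$ for all $d$ and all $A\subset\{0,\dots,N-1\}^d$. Kane and Tao \cite{KT} showed that $t_{2,2}=\log_26$, and the study of larger $N$ was begun in \cite{DGIM}. Shao \cite{S} proved that
\[
3-\frac{\log(3\sqrt3/4)+o(1)}{\log N}\leq t_{2,N}\leq3-\frac{c}{\log N}
\]
for some $c>0$, and conjectured that the lower bound is the truth. Bounds with a similar gap were obtained for all $k$ in \cite{BCK}. We close the gap.

\begin{corollary}\label{cubes}
For each $k\geq2$, as $N\to\infty$,
\[
t_{k,N}=k+1-\frac{\kappa_k+o(1)}{\log N},\qquad\text{where }\kappa_k=\frac{k+1}2\log(k+1)-k\log2.
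\]
\end{corollary}

The upper bound holds for any simple datum, and depends only on the size of the alphabet.

\begin{proposition}\label{alphabet}
Let $0<\kappa<\log(1/\BLa)$, let $N$ be sufficiently large, and put $\eta=\kappa/(n\log N)$. If each $f_j$ is supported on at most $N^{n_j}$ points, then
\begin{equation}\label{alph}
\sum_{x\in G^n}\prod_jf_j(L_jx)^{(1-\eta)p_j}\leq\prod_j\|f_j\|_1^{(1-\eta)p_j}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. Then along a sequence $N\to\infty$ there are inputs with $\|f_j\|_1=1$ and $\Lambda(\g)>1$, where $g_j=f_j^{1-\eta}$. By H\"older's inequality, for any set $S$,
\begin{equation}\label{hold}
\|g_j1_S\|_1\leq e^{\kappa n_j/n}\|f_j1_S\|_1^{1-\eta}.
\end{equation}

We first show that $\|f_j\|_\infty\to1$. Pass to a subsequence along which the mass of $f_j$ on $\{f_j\geq1/l\}$ converges for all $j$ and all integers $l\geq1$. Let $\alpha_j$ be the limit of these limits as $l\to\infty$. Choose $\delta=1/l\to0$ so slowly that $\delta^\eta\to1$ and that the masses of $f_j$ on $\{f_j\geq\delta\}$ and on $\{f_j\geq\delta^{2n}\}$ both tend to $\alpha_j$. Let $g_j'$ and $g_j''$ be the restrictions of $g_j$ to $\{f_j\geq\delta\}$ and $\{f_j<\delta^{2n}\}$.

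The rest of $g_j$ contributes $o(1)$ to $\Lambda(\g)$, by \eqref{hold} and \eqref{disc}. Where $g_i'$ and $g_j''$ are nonzero, we have $(g_i')^{1/n_i}\geq\delta$ and $(g_j'')^{1/n_j}\leq\delta^{3/2}$. Hence terms involving both kinds of function contribute $o(1)$, by Lemma~\ref{position}(b) applied to $e^{-\kappa}\g$. Since $g_j'\leq(1+o(1))f_j$, Theorem~\ref{main} and \eqref{hold} now give
\[
1<\Lambda(\g')+\Lambda(\g'')+o(1)\leq\prod_j\alpha_j^{p_j}+e^\kappa\BLa\prod_j(1-\alpha_j)^{p_j}+o(1).
\]
As $e^\kappa\BLa<1$, \eqref{amgm} forces $\alpha_j=1$ for every $j$. Then $\Lambda(\g'')\to0$, so $\Lambda(\f)\to1$. By Corollary~\ref{stab}, $\theta:=\max_j(1-\|f_j\|_\infty)\to0$.

Write $g_j$ as its largest atom, located at $y_j$, plus a remainder $r_j$. Then $\|r_j\|_1\lesssim\theta^{1-\eta}$. Expand $\Lambda(\g)$ according to the set $I$ of indices at which the atom is used. Every term with $I\neq\{1,\dots,m\}$ is $o(1)$. The remaining term is therefore nonzero, which means that $y_j=L_jx_0$ for some $x_0$ and all $j$. That term is at most $1-c\theta$.

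Any other term is a sum over $x_0+V_G$, where $V=\bigcap_{j\in I}\ker L_j$. It vanishes if $V=0$, because $r_j(y_j)=0$. If $V\neq0$, the maps $L_j$ with $j\notin I$ satisfy \eqref{rank} on all subspaces of $V$, and $\sum_{j\notin I}p_j>1$ by simplicity applied to a line in $V$. By \eqref{disc} the term is $O(\theta^{1+c'})$ for some $c'>0$. Thus $\Lambda(\g)\leq1-c\theta+O(\theta^{1+c'})\leq1$ eventually, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cubes}]
Take the $2^k$ forms $\ell_\omega=x+\omega\cdot h$ on $\R^{k+1}$, each with exponent $(k+1)/2^k$. At most $2^{r-1}$ of them vanish on a subspace of codimension $r$, and $2^{r-1}/r<2^k/(k+1)$ for $1\leq r\leq k$. So the datum is simple. Eisner and Tao \cite{ET} proved that $\|f\|_{U^k}\leq\|f\|_{2^k/(k+1)}$ on every locally compact abelian group, and that on $\R$ the best constant is $e^{-\kappa_k/2^k}$, attained by gaussians. With the Gowers--Cauchy--Schwarz inequality this gives $\BLt=1$ and $\BLa=\BL=e^{-\kappa_k}$.

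Applying \eqref{alph} to one coordinate at a time, we see that it holds on $G=\Z^d$ for functions supported in $\{0,\dots,N-1\}^d$. Taking every function to be $1_A$ gives $t_{k,N}\leq k+1-\kappa/\log N$ for each $\kappa<\kappa_k$ and all large $N$.

The lower bound is that of \cite{S,BCK}, and we recall the reason for it. Let $\phi$ be a gaussian of width $N/\log N$ centred at $N/2$, restricted to $\{0,\dots,N-1\}$ and normalised in $\ell^1$. Let $X\in\Z^{k+1}$ have law proportional to $\prod_\omega(\phi\circ\ell_\omega)^{(k+1)/2^k}$. By symmetry the $\ell_\omega X$ have a common law $\mu$. Riemann sums and Gibbs' inequality give
\[
-\kappa_k+o(1)=\log\Lambda(\phi,\dots,\phi)\leq H(X)-(k+1)H(\mu),
\]
and $H(\mu)=(1+o(1))\log N$. The set $A$ of $\mu$-typical sequences of length $d$ has $|A|\leq e^{dH(\mu)+o(d)}$ and $\mathcal P_k(A)\geq e^{dH(X)-o(d)}$. Hence $t_{k,N}\geq H(X)/H(\mu)$, as required.
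\end{proof}

\subsection{Information theory}
Let $X_1,X_2,\dots$ be independent copies of a finitely supported random variable in a torsion-free abelian group, and let $S_k=X_1+\dots+X_k$. Tao \cite{T} proved the case $k=1$ of the next result and conjectured the general case. It was verified for log-concave distributions on $\Z$ by Gavalakis \cite{G}, and we know of no earlier proof in general. It is not a formal consequence of Theorem~\ref{main}, but it too follows by finding a long progression and then a scale at which gaussian smoothing is free.

\begin{theorem}\label{entropy}
For each $k\geq1$ and $\eps>0$, if $H(X_1)$ is sufficiently large in terms of $k$ and $\eps$, then
\[
H(S_{k+1})\geq H(S_k)+\frac12\log\frac{k+1}k-\eps.
\]
\end{theorem}

\begin{proof}
Implicit constants may depend on $k$. We use the inequality $H(A+B+C)-H(A+B)\leq H(B+C)-H(B)$ for independent variables, and its analogue for the differential entropy $h$. Both are instances of data processing.

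We may assume that $H(S_{k+1})-H(S_k)\leq1$, and so $H(S_{2k})-H(S_k)\leq k$. Tao's inverse theorem \cite[Theorem 1.8]{T} then provides a variable $U$, uniform on a generalised arithmetic progression of rank $O(1)$, and a coupling for which $H(S_k-U)=O(1)$. Since $H(U)\geq H(X_1)-O(1)$, some nonzero generator $v$ has a side length $M$ that tends to infinity with $H(X_1)$. Embed the group generated by all these variables and $v$ in $\R$, sending $v$ to $1$.

Let $V$ be uniform on $\{0,\dots,M-1\}$ and let $Z,Z'$ be standard gaussians, independent of each other and of everything else. Then $H(U+V)\leq H(U)+\log2$, whence
\[
H(S_{k+1}+V)\leq H(S_k+V)+1\leq H(U+V)+O(1)\leq H(S_{k+1})+O(1).
\]
Put $\phi(t)=h(S_{k+1}+\sqrt t\,Z)$ and $W=V+Z$. By data processing, $h(S_{k+1}+W)\leq\phi(1)+O(1)$. The density of $W$ is $O(1/M)$ and the variance of $W+MZ'$ is $O(M^2)$, so
\[
\phi(M^2)\leq h(S_{k+1}+W+MZ')\leq h(S_{k+1}+W)+h(W+MZ')-h(W)\leq\phi(1)+O(1).
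\]
Let $\lambda=(k+1)/k$. By the pigeonhole principle there is $t$ with $\phi(\lambda t)-\phi(t)=O(1/\log M)$.

Artstein, Ball, Barthe and Naor \cite{ABBN} proved the inequality of the theorem, with $h$ in place of $H$ and with $\eps=0$, for real variables with a density and finite variance. Apply it to the $X_i$ perturbed by independent gaussians of variance $t/k$. This gives $\phi(\lambda t)\geq h(S_k+\sqrt t\,Z)+\frac12\log\lambda$. One more use of data processing yields
\[
H(S_{k+1})-H(S_k)\geq\phi(t)-h(S_k+\sqrt t\,Z)\geq\tfrac12\log\lambda-O(1/\log M).\qedhere
\]
\end{proof}

\section{The proof strategy}\label{strategy}

Given inputs $\f$ and $\g$, and a point $x\in G^n$, let $h_j^x(z)=f_j(z)g_j(L_jx-z)$. Changing the order of summation gives Ball's identity \cite{Ball,BCCT}
\begin{equation}\label{ball}
\Lambda(\f)\Lambda(\g)=\sum_{x\in G^n}\Lambda(\h^x),\qquad\|h_j^x\|_1=f_j*g_j(L_jx).
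\end{equation}
If the localised inputs $\h^x$ obey \eqref{disc} with a constant $\cC$, it follows that $\Lambda(\f)\Lambda(\g)\leq\cC\,\Lambda(\f*\g)$. When $\g$ is nearly extremal for $\cC$, the factors $\Lambda(\g)$ and $\cC$ cancel and nothing is lost. This cancellation drives the induction in \cite{BBBCF}, where $\g$ is gaussian.

We let $\cC_*$ be the best constant for diffuse inputs. Gaussians cannot serve as $\g$, since their near-extremality for $\cC_*$ is what we are trying to prove. Instead we take $\g=\f$. Suppose that $\f$ is dense in a large progression. Then the $\h^x$ are still diffuse, while $\f*\f$ is nearly invariant under a copy of $\Z^n$. Such inputs cannot distinguish sums from integrals, so they form a base case to which \eqref{BL} applies. The outcome is
\[
\cC_*^2\leq\cC_*\BLa,
\]
which is the theorem.

Without additive structure the $\h^x$ may collapse to a few points, and the argument breaks down. Theorem~\ref{inverse} shows that a fixed proportion of any near-extremiser has the required structure. A splitting argument, in the manner of Lions \cite{Li}, shows that this is enough.

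\section{Modular lattices and a proof of Theorem \ref{lattice}}\label{seclat}

\subsection{Preliminaries}
The lattice $\cL$ is modular and of finite length. We use a standard fact about such lattices \cite{Bi}. An interval is complemented if and only if its top is a join of atoms of the interval, and if and only if its bottom is a meet of coatoms. In that case all its subintervals are complemented.

For nonzero $A\in\cL$, let $\rad A$ be the intersection of the maximal members of $\cL$ properly contained in $A$, and put $\rad0=0$.

\begin{lemma}\label{radical}
If $A\subset B$ then $\rad A\subset\rad B$. In general, $\rad(A+B)\subset\rad A+\rad B$.
\end{lemma}

\begin{proof}
Let $A\subset B$, and let $Y$ be maximal in $B$. Either $A\subset Y$ or, by modularity, $A\cap Y$ is maximal in $A$. In both cases $\rad A\subset Y$.

For the second claim put $Y=\rad A+\rad B$. The space $A$ is a sum of $\rad A$ and elements covering it, and likewise for $B$. After adding $Y$, each of these elements equals $Y$ or covers it. So the interval $[Y,A+B]$ is complemented, and hence $Y\supset\rad(A+B)$.
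\end{proof}

\subsection{Key lemmas}
The filtration in the next proof is the weight filtration of Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP}. We derive the one property of it that we need.

\begin{lemma}\label{compl}
The lattice $\cL$ is complemented.
\end{lemma}

\begin{proof}
A maximal chain $0=A_0\subset\dots\subset A_k=\Q^n$ in $\cL$ and real weights $w_1\geq\dots\geq w_k$ define a filtration $(F_s)_{s\in\R}$, by $F_s=A_i$ with $i=\#\{l:w_l\geq s\}$. Its \emph{cost} is $\sum_iw_i^2\dim(A_i/A_{i-1})$. Call it \emph{admissible} if $\rad F_s\subset F_{s+1}$ for all $s$. The iterated radicals of $\Q^n$ provide an example.

Let $\rho(i)$ be the least index with $\rad A_i\subset A_{\rho(i)}$. By Lemma~\ref{radical}, admissibility means that $w_{\rho(i)}\geq w_i+1$ whenever $\rho(i)\geq1$. These are closed conditions on the weights, and there are finitely many possibilities for $\rho$ and for the dimensions. Hence there is an admissible filtration of least cost, which we fix.

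For $U\in\cL$ let
\[
w(U)=\sum_iw_i\dim\bigl((U\cap A_i)/(U\cap A_{i-1})\bigr).
\]
Adding a constant to all the weights preserves admissibility, so minimality gives $w(\Q^n)=0$. By Lemma~\ref{radical}, the filtration $F_s+(U\cap F_{s-\tau})$ is admissible for each $\tau>0$. When $\tau$ is smaller than the gaps between distinct weights, its cost exceeds that of $(F_s)$ by $2\tau w(U)+\tau^2\dim U$. Therefore $w(U)\geq0$. On the other hand,
\[
w(U)=w(U)-\frac{\dim U}nw(\Q^n)=\int_\R\Bigl(\dim(U\cap F_s)-\frac{\dim U}n\dim F_s\Bigr)ds.
\]
Taking $U=\ker L_j$ and summing with the weights $p_j$, we obtain
\[
0\leq\int_\R\Bigl(\dim F_s-\sum_jp_j\dim L_jF_s\Bigr)ds.
\]
By simplicity, every $F_s$ is $0$ or $\Q^n$. Admissibility then gives $\rad\Q^n=0$, so $\cL$ is complemented.
\end{proof}

Fix a decomposition $\Q^n=U_1\oplus\dots\oplus U_k$ into atoms of $\cL$. Some kernel is nonzero and proper, so $k\geq2$. Put $Y_a=\sum_{i\neq a}U_i$. Call distinct indices $a,b$ \emph{adjacent} if some atom lies in neither $Y_a$ nor $Y_b$.

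\begin{lemma}\label{adj}
The adjacency graph is connected. If $a$ and $b$ are adjacent, then $U_a$ and $U_b$ have a common complement $Y_{ab}\in\cL$ containing $U_i$ for all $i\neq a,b$. All atoms of $\cL$ have the same dimension $d$.
\end{lemma}

\begin{proof}
If the graph were disconnected, we could write $\Q^n=V\oplus V'$ nontrivially, with every atom lying in $V$ or in $V'$. Each $\ker L_j$ is a sum of atoms, so we would have $\dim L_jV+\dim L_jV'=n_j$. Adding the strict inequalities \eqref{rank} for $V$ and $V'$ would then give $n<n$.

An atom $W$ that does not lie in the coatom $Y_a$ is a complement of $Y_a$. So if $W$ witnesses the adjacency of $a$ and $b$, we may take $Y_{ab}=W+\sum_{i\neq a,b}U_i$. Finally, every atom shares a complement $Y_a$ with some $U_a$. Any two atoms are thus linked by a chain in which consecutive terms have a common complement.
\end{proof}

\subsection{Proof of Theorem \ref{lattice}}
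It remains to prove irreducibility. Let $V$ be an $\cR$-submodule of $\Q^n$. It splits along every decomposition of $\Q^n$ into members of $\cL$. Two members with a common complement therefore meet $V$ in the same dimension, and by the last proof all atoms meet $V$ in the same dimension $d'$. Each $U\in\cL$ is a direct sum of atoms, so $\dim(V\cap U)=(d'/d)\dim U$. Hence $\dim V=(d'/d)n$ and $\dim L_jV=(d'/d)n_j$. This gives equality in \eqref{rank}, so $V$ is $0$ or $\Q^n$. \qed

\medskip
By Wedderburn's theorem, $\cR$ is a simple algebra, and every $\cR$-module is a direct sum of copies of $\Q^n$. This applies in particular to $G^n$ and to $\cR$ itself.

\section{Proof of Theorem \ref{inverse}}\label{secinv}

We use the following facts, which may be found in \cite[Chapters 2 and 5]{TV}. A progression $Q$ of bounded rank satisfies $Q+Q\preceq Q$, and $qQ\preceq Q$ for each fixed rational dilation factor $q$. By Ruzsa's covering lemma,
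\begin{equation}\label{cover}
Z\preceq Q\ \text{ and }\ |Z|\gtrsim|Q|\quad\Longrightarrow\quad Q\preceq Z-Z.
\end{equation}
Finally, let $A$ be a finite subset of a torsion-free abelian group with additive energy $\gtrsim|A|^3$. By the Balog--Szemer\'edi and Freiman theorems, there is a progression of rank $O(1)$ and size $O(|A|)$, a translate of which contains $\gtrsim|A|$ elements of $A$.

Our first lemma says that no projection of the summand can be unexpectedly concentrated.

\begin{lemma}\label{position}
There is $\sigma>0$ with the following property. Suppose that $\|f_j\|_1\leq1$ and $K\geq1$, and put $F=\prod_j(f_j\circ L_j)^{p_j}$.
\begin{itemize}
\item[(a)] If $L:\Q^n\to\Q^l$ is a surjection and $\|f_0\|_1\leq1$, then the sum of $F$ over the set where $f_0(Lx)\geq KF(x)^{l/n}$ is at most $K^{-\sigma}$.
\item[(b)] Outside a set on which $F$ sums to at most $mK^{-\sigma}$, we have, for all $j$,
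\[
K^{-P/p_j}F(x)^{n_j/n}\leq f_j(L_jx)\leq KF(x)^{n_j/n}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Only finitely many patterns of dimensions occur in \eqref{rank}. So for small $\sigma$ we have $\dim V\leq(1-\sigma)\sum_jp_j\dim L_jV$ for all proper $V$. It follows that the maps $L,L_j$, with exponents $\sigma$ and $(1-\sigma l/n)p_j$, satisfy \eqref{rank}. By \eqref{disc},
\[
\sum_xf_0(Lx)^\sigma F(x)^{1-\sigma l/n}\leq1,
\]
which gives (a). Taking $L=L_j$ and $f_0=f_j$ gives the upper bounds in (b). These imply the lower bounds, because $\sum_jp_jn_j=n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
\emph{Step 1: passing to sets.} Let $C$ be large. For $N\in2^\Z$, let $E_j(N)$ be the set where $C^{-1}\leq N^{n_j}f_j\leq C$, and let $\Lambda_N$ be the value of $\Lambda$ on the restrictions of the $f_j$ to these sets. By Lemma~\ref{position}(b), $\sum_N\Lambda_N\geq\eta/2$. By \eqref{disc},
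\[
\sum_N\Lambda_N^{1/P}\leq\sum_N\sum_j\|f_j1_{E_j(N)}\|_1\lesssim1.
\]
Since $P>1$, some $N$ has $\Lambda_N\gtrsim1$. Fix it, and let $E=\{x:L_jx\in E_j(N)\text{ for all }j\}$. Then $|E_j(N)|\lesssim N^{n_j}$, $F\sim N^{-n}$ on $E$, and $|E|\sim N^n$.

\emph{Step 2: the members of $\cL$ are rich.} We claim that
\begin{equation}\label{rich}
\begin{gathered}
\text{for $U\in\cL$ and $\tau>0$, all but $\tau|E|$ points of $E$}\\
\text{lie in $O_{U,\tau}(N^{\codim U})$ cosets of $U_G$.}
\end{gathered}
\end{equation}
Let $X$ be uniform on $E$, let $\mu_U$ be the law of $X$ modulo $U_G$, and put
\[
\xi_U=-\log\bigl(N^{\codim U}\mu_U(X)\bigr).
\]
Lemma~\ref{position}(a) with $f_0=\mu_U$ shows that $\mathbb P(\xi_U<-\lambda)\lesssim e^{-\sigma\lambda}$. So the negative part of $\xi_U$ has bounded expectation. Also $\mathbb E\xi_U=H(\mu_U)-(\codim U)\log N$, and submodularity of entropy gives
\[
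\mathbb E\xi_{U\cap U'}+\mathbb E\xi_{U+U'}\leq\mathbb E\xi_U+\mathbb E\xi_{U'}.
\]
We have $\mathbb E\xi_U\leq O(1)$ when $U$ is $0$, $\Q^n$ or a kernel. By induction, $\mathbb E|\xi_U|\lesssim_U1$ for every $U\in\cL$. Markov's inequality now gives \eqref{rich}.

\emph{Step 3: finding the progression.} Write $x=x_1+\dots+x_k$ with $x_a\in(U_a)_G$. For each $a$ choose an adjacent index $b=b(a)$. By \eqref{rich} there is $E'\subset E$, with $|E'|\geq|E|/2$, such that for every $a$:
\begin{itemize}
\item the coordinate $x_a$ ranges, on $E'$, over a set $A_a$ of size $O(N^d)$;
\item $E'$ meets $O(N^d)$ cosets of $(Y_{ab})_G$.
\end{itemize}
We shrink $E'$ once for each $a$, keeping $|E'|\gtrsim N^n$.

Let $A_a'$ be the set of values that $x_a$ takes at least $|E'|/(2|A_a|)$ times on $E'$. These values account for at least half of $E'$. Fixing the coordinates other than $x_a$ and $x_b$ by the pigeonhole principle, we find $\gtrsim N^{2d}$ pairs in $A_a'\times A_b$ whose sums take $O(N^d)$ values modulo $(Y_{ab})_G$. Both $(U_a)_G$ and $(U_b)_G$ inject into the quotient by this subgroup. Two applications of the Cauchy--Schwarz inequality therefore show that $A_a'$ has additive energy $\gtrsim N^{3d}$.

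So there is a progression $Q_a\subset(U_a)_G$, of rank $O(1)$ and size $O(N^d)$, a translate of which contains $\gtrsim N^d$ elements of $A_a'$. Keep the points of $E'$ for which $x_a$ lies in this translate. By the definition of $A_a'$ there are $\gtrsim N^n$ of them.

At the end of this process, $E'$ lies in a translate of $Q=Q_1+\dots+Q_k$, and $|Q|\sim N^n$.

\emph{Step 4: its properties.} For $U\in\cL$ let $Z_U=(Q-Q)\cap U_G$. By \eqref{rich}, some coset of $U_G$ contains $\gtrsim_UN^{\dim U}$ points of $E'$. Hence $|Z_U|\gtrsim_UN^{\dim U}$.

For $U=\ker L_j$ we have $|L_jQ|\,|Z_U|\leq|Q+Q-Q|$, and so $|L_jQ|\lesssim N^{n_j}$. Put $T_j=L_jE'\subset E_j(N)$. Then $|T_j|\leq|L_jQ|$, while $N^n\lesssim\prod_j|T_j|^{p_j}$ by \eqref{disc}. This proves (i).

Now let $\pi$ be the projection onto $U$ along $U'$, where $U,U'\in\cL$ are complementary. The set $Z=Z_U+Z_{U'}$ satisfies $Z\preceq Q$ and $|Z|\gtrsim N^n$. By \eqref{cover}, $Q\preceq Z-Z$, whence $\pi Q\preceq Z_U-Z_U\preceq Q$. The property $RQ\preceq Q$ is preserved by sums, products and rational multiples, so (ii) follows.
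\end{proof}

Each projection $L_iQ$ determines $Q$, in the following sense.

\begin{lemma}\label{comm}
Let $Q$ and $Q'$ be progressions of bounded rank satisfying Theorem~\ref{inverse}\textup{(ii)}. If $L_iQ'\preceq L_iQ$ for some $i$, then $Q'\preceq Q$.
\end{lemma}

\begin{proof}
Let $\pi\in\cR$ be a projection along $\ker L_i$. It factors through $L_i$, so $\pi Q'\preceq\pi Q\preceq Q$. Since $\cR$ is simple and $\pi\neq0$, the identity is a finite sum $\sum_lR_l\pi R_l'$ with $R_l,R_l'\in\cR$. Hence $Q'\subset\sum_lR_l\pi R_l'Q'\preceq Q$.
\end{proof}

\section{The inequality for diffuse inputs}\label{secmain}

\subsection{Setting up the recursion}
Let $\cC(\delta)$ be the supremum of $\Lambda(\f)$ over all $G$ and all inputs with $\|f_j\|_1\leq1$ and $\|f_j\|_\infty\leq\delta$ for \emph{every} $j$. Put $\cC_*=\lim_{\delta\to0}\cC(\delta)$. By \eqref{disc}, $\cC_*\leq1$.

\begin{lemma}\label{gauss}
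We have $\cC_*\geq\BLa$, and this is witnessed by inputs on $\Z$.
\end{lemma}

\begin{proof}
Let $\gamma_j$ be gaussians on $\R^{n_j}$, and let $u_j$ be finitely supported functions on $(\Q/\Z)^{n_j}$. On $G=\Q$ put $f_j(y)=\gamma_j(y/T)u_j(y\bmod\Z^{n_j})$. Only finitely many cosets of $\Z^n$ contribute to $\Lambda(\f)$, so the example lives on a cyclic subgroup of $\Q$. As $T\to\infty$, Riemann sums give
\[
T^{-n}\Lambda(\f)\to\Lambda(\mathbf u)\int_{\R^n}\prod_j\gamma_j(L_jx)^{p_j}\,dx,\qquad T^{-n_j}\|f_j\|_1\to\|u_j\|_1\int\gamma_j,
\]
while $\|f_j\|_\infty$ stays bounded. Now optimise in the $u_j$ and, using Lieb's theorem, in the $\gamma_j$.
\end{proof}

An $\cR$-linear map $\iota:\Q^n\to G^n$ sends $\ker L_j$ into $(\ker L_j)_G$, because this kernel is the range of a projection in $\cR$. It therefore induces linear maps $\iota_j:\Q^{n_j}\to G^{n_j}$ with $\iota_jL_j=L_j\iota$.

\begin{proposition}[Base case]\label{base}
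Let $\iota:\Q^n\to G^n$ be nonzero and $\cR$-linear. Suppose that $\|f_j(\cdot+\iota_je)-f_j\|_1\leq\eps$ for every $j$ and every standard basis vector $e$ of $\Z^{n_j}$. Then
\[
\Lambda(\f)\leq\BLa\prod_j(\|f_j\|_1+C\eps)^{p_j},
\]
where $C$ depends only on the datum.
\end{proposition}

\begin{proof}
The range of $\iota$ is a copy of $\Q^n$, and it has a complementary submodule that is a direct sum of such copies. So there is an $\cR$-isomorphism $G^n\to(\Q\oplus G')^n$ that turns $\iota$ into the inclusion of $\Q^n$. This isomorphism respects the kernels of the $L_j$, and so transports $\Lambda$ to $\Lambda$. We may thus assume that $G=\Q\oplus G'$ and that the $\iota_j$ are the inclusions.

Choose $\rho$ so that $|L_j\lfloor x\rfloor-\lfloor L_jx\rfloor|\leq\rho$ for all $x\in\R^n$ and all $j$. Let $f_j^\sharp(y)$ be the maximum of $f_j(y+z)$ over $z\in\Z^{n_j}$ with $|z|\leq\rho$. Then $\|f_j^\sharp\|_1\leq\|f_j\|_1+C\eps$. For $x_0\in G^n$, the euclidean inequality \eqref{BL} gives
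\[
\sum_{z\in\Z^n}\prod_jf_j(L_jx_0+L_jz)^{p_j}\leq\int_{\R^n}\prod_jf_j^\sharp(L_jx_0+\lfloor L_jx\rfloor)^{p_j}\,dx\leq\BL\prod_j\bar f_j(L_jx_0)^{p_j},
\]
where $\bar f_j(y)=\sum_{z\in\Z^{n_j}}f_j^\sharp(y+z)$ is a function on $(\Q/\Z\oplus G')^{n_j}$. Sum in $x_0$ over $(\Q/\Z)^n$, using the definition of $\BLt$, and then over $(G')^n$, using \eqref{disc}.
\end{proof}

The next statement concerns sequences of inputs. The sequence index is suppressed, and implicit constants do not depend on it.

\begin{proposition}[Recursive inequality]\label{rec}
Suppose that $N\to\infty$, and that $Q\subset G^n$ is a progression of rank $O(1)$ with $|Q|\sim N^n$, $|L_jQ|\sim N^{n_j}$ and $RQ\preceq Q$ for each $R\in\cR$. If $\|f_j\|_1\leq1$, $f_j\lesssim N^{-n_j}$ and $\operatorname{supp}f_j\preceq L_jQ$, then
\[
\Lambda(\f)^2\leq\cC_*\BLa\prod_j\|f_j\|_1^{2p_j}+o(1).
\]
\end{proposition}

Before proving this, we show how it completes the argument.

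\begin{proof}[Proof of Theorem \ref{main}]
We first show that $\cC_*\leq\BLa$. Take a sequence of inputs with $\|f_j\|_1\leq1$, $\|f_j\|_\infty\to0$ and $\Lambda(\f)\to\cC_*$. Apply Theorem~\ref{inverse} with $\eta=\cC_*/2$ to obtain $N$ and $Q$. By (i), $N\to\infty$.

For an integer $K$, call a set \emph{$K$-good} for $f_j$ if it is covered by $K$ translates of $L_jQ$ and $f_j\leq KN^{-n_j}$ on it. Pass to a subsequence along which the largest mass of $f_j$ on a $K$-good set converges, to $a_j(K)$ say, for all $j$ and $K$. These numbers increase with $K$ to limits $a_j$. By (i), there is $c_0>0$ such that $a_j(K)\geq c_0$ for all large $K$.

Fix $\eta>0$. Let $c(\eta)>0$ be the lower bound for $\|f_j1_{T_j}\|_1$ that Theorem~\ref{inverse} supplies at level $\eta$. Choose $K$ so large that $a_j(K)\geq c_0$ and $a_j(K)>a_j-c(\eta)$ for all $j$. Let $f_j'$ be the restriction of $f_j$ to a $K$-good set of largest mass, and let $f_j''=f_j-f_j'$. The two pieces have disjoint supports, so $\Lambda(\f)$ is a sum of $2^m$ terms.

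We claim that each mixed term is eventually less than $\eta$. Suppose instead that a term involving $f_i'$ and $f_j''$ is at least $\eta$ along a subsequence. Theorem~\ref{inverse}, applied to the inputs of that term, gives $N'$, $Q'$ and sets $T_l'$. On $T_i'$ we have
\[
(N')^{-n_i}\sim f_i'\leq KN^{-n_i},
\]
so $N'\gtrsim N$. Also $T_i'\preceq L_iQ$, so \eqref{cover} gives $L_iQ'\preceq T_i'-T_i'\preceq L_iQ$. By Lemma~\ref{comm}, $Q'\preceq Q$. Therefore $T_j'$ is $K'$-good for $f_j$, for some $K'$ independent of the sequence index. Since $f_j''$ has mass at least $c(\eta)$ on $T_j'$, we obtain
\[
a_j(K+K')\geq a_j(K)+c(\eta)>a_j.
\]
This is impossible, and the claim is proved.

We estimate $\Lambda(\f')$ by Proposition~\ref{rec}, and $\Lambda(\f'')$ by homogeneity and the definition of $\cC_*$. In the limit,
\[
\cC_*\leq(\cC_*\BLa)^{1/2}\prod_ja_j(K)^{p_j}+\cC_*\prod_j(1-a_j(K))^{p_j}+2^m\eta.
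\]
By \eqref{amgm}, the right side is at most $t(\cC_*\BLa)^{1/2}+(1-t)\cC_*+2^m\eta$ for some $t\geq c_0$. Hence
\[
\cC_*\leq(\cC_*\BLa)^{1/2}+2^m\eta/c_0.
\]
Letting $\eta\to0$ gives $\cC_*\leq\BLa$. Together with Lemma~\ref{gauss}, this shows that $\BLa=\cC_*\leq1$, and that the constant is sharp on $\Z$.

Finally, suppose that $\|f_j\|_1=1$ for all $j$, but only that $\|f_i\|_\infty\leq\delta$ for one $i$. Outside the exceptional set of Lemma~\ref{position}(b), every $f_j(L_jx)$ is at most
\[
\delta'=\max_jK(K^{P/p_i}\delta)^{n_j/n_i}.
\]
Discarding the values of the $f_j$ that exceed $\delta'$, we see that $\Lambda(\f)\leq\cC(\delta')+mK^{-\sigma}$. Choose $K$ large and then $\delta$ small.
\end{proof}

\subsection{Almost periods}
It remains to prove Proposition~\ref{rec}. The following lemma brings $\f*\f$ within reach of the base case. It is a simple instance of the almost-periodicity of convolutions; compare \cite{CS}.

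\begin{lemma}\label{period}
Assume the hypotheses of Proposition~\ref{rec}, and let $\eps>0$. For large $N$ there is a nonzero $\cR$-linear map $\iota:\Q^n\to G^n$ such that
\[
\|(f_j*f_j)(\cdot+\iota_je)-f_j*f_j\|_1\lesssim\eps
\]
for every $j$ and every standard basis vector $e$ of $\Z^{n_j}$.
\end{lemma}

\begin{proof}
Since $Q$ has bounded rank and $|Q|\to\infty$, there are $u\neq0$ and $M\to\infty$ with $lu\in Q$ for $|l|\leq M$. Decompose $\cR$ as a direct sum of copies of $\Q^n$, by means of finitely many fixed $\cR$-linear maps $\lambda:\Q^n\to\cR$. For one of them, the $\cR$-linear map $\iota'(x)=\lambda(x)u$ is nonzero.

For each pair $(j,e)$, fix $\tilde e\in\Q^n$ with $L_j\tilde e=e$. Then
\[
\{l\,\iota_j'e:|l|\leq M\}\subset L_j\lambda(\tilde e)Q\preceq L_jQ.
\]
So the translates $g_l=f_j(\cdot+l\,\iota_j'e)$, $0\leq l\leq M$, are supported in a common set $B\preceq L_jQ$. They satisfy $\|g_l\|_2\lesssim N^{-n_j/2}$.

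Convolution with $f_j$, as an operator on $\ell^2(B)$ with values in $\ell^2(G^{n_j})$, has Hilbert--Schmidt norm $|B|^{1/2}\|f_j\|_2\lesssim1$. It is therefore within $\eps$, in operator norm, of an operator of rank $O(\eps^{-2})$ and norm $O(1)$. Hence it maps the unit ball into $O_\eps(1)$ balls of radius $2\eps$. When $M$ is large, the pigeonhole principle gives $l\neq l'$ such that
\[
\|f_j*g_l-f_j*g_{l'}\|_2\lesssim\eps N^{-n_j/2}
\]
simultaneously for all pairs $(j,e)$. These differences are supported on $O(N^{n_j})$ points, so their $\ell^1$ norms are $O(\eps)$. Take $\iota=(l-l')\iota'$.
\end{proof}

\subsection{Proof of the recursive inequality}
Apply \eqref{ball} with $\g=\f$. Suppose first that $x$ satisfies
\begin{equation}\label{good}
f_j*f_j(L_jx)\geq N^{-n_j-1/2}\qquad\text{for all }j.
\end{equation}
Since $\|h_j^x\|_\infty\lesssim N^{-2n_j}$, we then have $\|h_j^x\|_\infty\leq CN^{-1/2}\|h_j^x\|_1$. Therefore
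\[
\Lambda(\h^x)\leq\cC(CN^{-1/2})\prod_j\bigl(f_j*f_j(L_jx)\bigr)^{p_j}.
\]
For the remaining $x$ we bound $\Lambda(\h^x)$ by \eqref{disc}. The function $f_j*f_j$ is supported on $O(N^{n_j})$ points, so its values below $N^{-n_j-1/2}$ have total mass $O(N^{-1/2})$. A second application of \eqref{disc} shows that the points where \eqref{good} fails contribute $o(1)$ in all. Thus
\[
\Lambda(\f)^2\leq\cC_*\,\Lambda(\f*\f)+o(1).
\]
By Lemma~\ref{period} and Proposition~\ref{base}, $\Lambda(\f*\f)\leq\BLa\prod_j\|f_j\|_1^{2p_j}+o(1)$. This proves Proposition~\ref{rec}. \qed

\end{document}
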